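# Mason's inequalities for delta-matroids and rapid mixing of Kotzig's chain on Euler tours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Larson's conjecture, in its strongest form, that the numbers of independent sets of a delta-matroid are ultra log-concave. We also prove that Kotzig's Markov chain on Euler tours mixes in polynomial time on every Eulerian multigraph. Both results come from one identity for a polynomial analogous to the one in Schweitzer's proof of ultra log-concavity for matroid intersection. The identity also gives an optimal spectral gap for a natural walk on any delta-matroid, and edge expansion at least 1 for every delta-matroid polytope.

## 1. Introduction

Let $C_1,\dots,C_n$ be disjoint nonempty finite sets, called *classes*. A *subtransversal* is a set $I\subseteq\bigcup_s C_s$ with at most one element in each class. Its *holes* are the elements of $h(I)=\{s:I\cap C_s=\emptyset\}$. A *transversal* is a subtransversal without holes. A *completion* of $I$ is a transversal containing $I$.

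Let $\mathcal I$ be a family of subtransversals, called *independent*. We call $\mathcal I$ *locally matroidal* if, for every transversal $T$, the members of $\mathcal I$ contained in $T$ are the independent sets of a matroid on $T$. Write $\mathcal B$ for the set of independent transversals. We fix weights $\lambda_a>0$ and put $\lambda(I)=\prod_{a\in I}\lambda_a$.

A *multimatroid* [Bo] is a locally matroidal family with one more property: if $I\in\mathcal I$ and $s\in h(I)$, then $I+a$ is dependent for at most one $a\in C_s$.

*Delta-matroids* are the multimatroids whose classes all have two elements (see [Bo] and [La, §2]). The members of $\mathcal B$ are then called *feasible sets*, and the independent sets are their subsets. We regard transversals as vertices of the $n$-cube. The *polytope* of the delta-matroid is the convex hull of $\mathcal B$.

### 1.1 Mason's conjecture for delta-matroids

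Mason's conjecture for matroids was proved in [ALOV3, BH]. Let $a_k$ be the number of independent $k$-sets of a delta-matroid. Larson [La, Conjecture 1.5] conjectured that $a_k^2\ge\gamma\, a_{k-1}a_{k+1}$ for $1\le k\le n-1$, with each of the constants

$$
\gamma_1=\frac{n-k+1}{n-k},\qquad
\gamma_2=\frac{2n-k+1}{2n-k}\cdot\frac{k+1}{k},\qquad
\gamma_3=\frac{n-k+1}{n-k}\cdot\frac{k+1}{k}.
$$

The third form implies the other two.

The best previous results assume an *enveloping matroid*, which is a compatible matroid on all $2n$ elements. Not every delta-matroid has one. Under this assumption, Eur, Fink, Larson and Spink [EFLS] proved the first form and Larson [La] proved the second.

The third form was open even under this assumption. It was known for the delta-matroid formed by the independent sets of a matroid [La]. For the delta-matroid formed by the bases of a matroid $M$, it follows by applying Schweitzer's [Sc, Corollary 3] to $M$ and its dual.

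**Theorem A.** *For every locally matroidal family, the polynomial*

$$R(x,z)=\sum_{I\in\mathcal I}\lambda(I)\,z^{|I|}\prod_{s\in h(I)}x_s$$

*is Lorentzian. Hence the numbers $a_k=\sum_{I\in\mathcal I,\,|I|=k}\lambda(I)$ satisfy $a_k^2\ge\gamma_3\,a_{k-1}a_{k+1}$. In particular, all three forms of Larson's conjecture hold for all delta-matroids.*

### 1.2 Random walks on delta-matroids

The *relaxation time* $t_{\rm rel}$ of a reversible Markov chain is the inverse of its spectral gap.

Consider a multimatroid whose classes have at least two elements, and let $\mu$ be the distribution on $\mathcal B$ proportional to $\lambda$. The *flip–repair walk* moves from $B\in\mathcal B$ as follows. Delete a uniformly random element of $B$, obtaining $I$.

- If all completions of $I$ are independent, move to one of them, chosen with probability proportional to $\lambda$.
- Otherwise let $U$ be the unique dependent completion. Let $N(U)$ be the set of members of $\mathcal B$ that differ from $U$ in exactly one class. Move to a member of $N(U)$, chosen with probability proportional to $\lambda$.

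Anari [An] introduced a walk of this kind for directed Euler tours and proved near-linear mixing in that determinantal setting. For matroid bases, rapid mixing and the Mihail–Vazirani edge expansion bound were proved in [ALOV2].

**Theorem B.**

1. *The flip–repair walk has $t_{\rm rel}\le n$. Equality holds when all transversals are independent.*
2. *The graph of every delta-matroid polytope has edge expansion at least 1.*
3. *There is a fully polynomial randomized approximation scheme (FPRAS) for the number of feasible sets of any delta-matroid, given a feasibility oracle and one feasible set.*

When an oracle for an enveloping matroid is available, part 3 follows from the recent FPRAS for common bases of two matroids [OAI, CL]. Theorem B needs no such matroid.

### 1.3 Kotzig's chain

Let $G$ be a connected multigraph with vertex set $V$ and $m$ edges, in which each vertex $v$ has even degree $2d_v$. Loops are allowed. Let $\Delta$ be the maximum degree. We assume $\Delta\ge4$, since otherwise there is only one tour.

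A *transition system* pairs the half-edges at every vertex. Its $m$ pairs are called *passages*. It decomposes the edges into closed trails, called *circuits*. An *Euler tour* is a transition system with one circuit.

Two passages at the same vertex can be re-paired in two other ways. Each is called a *switch*.

- If the passages lie on different circuits, both switches merge these circuits.
- If they lie on the same circuit, one switch splits it in two. The other reverses the segment between the passages and is called a *reversal*.

*Kotzig's chain* uses the reversals of [Ko]. From a tour, choose a uniformly random passage, and then a uniformly random passage at the same vertex. If they are distinct, perform the reversal with probability $1/2$.

Tetali and Vempala [TV] introduced a chain with these moves and published a rapid mixing result for maximum degree at most 6. We do not use that result. To my knowledge, no polynomial bound was known for general Eulerian graphs.

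Counting tours exactly is #P-complete [BW]. Chen and Liu [CL] recently obtained an FPRAS by reduction to their algorithm for common bases, which takes time $\widetilde O(N^{13}/\varepsilon^2)$ on $N$ elements. That algorithm runs a different chain on a relaxed state space.

**Theorem C.** *On every such multigraph, Kotzig's chain has*

$$t_{\rm rel}\le 54\,m\,|V|\ln^2\Delta .$$

*The split–merge chain of §5.2 has $t_{\rm rel}\le 9m\ln\Delta$. From any initial tour, each chain is within total variation distance $\varepsilon$ of uniform after $\lceil t_{\rm rel}(m\ln\Delta+\ln(1/\varepsilon))\rceil$ steps.*

Choosing a uniformly random vertex first changes the probability of each reversal by only a polynomial factor. So that variant also mixes rapidly.

### 1.4 Method and credit

Schweitzer's idea [Sc] is to pair two matroidal structures element by element, keeping a variable $x_s$ for each element left unmatched. The resulting polynomial is Lorentzian even though the family being counted is not a matroid. Our $R$ is the analogue of his polynomial, with holes as the unmatched elements.

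He obtains his polynomial by applying a differential operator to a Lorentzian polynomial. A general delta-matroid has no ambient matroid to supply that starting polynomial. Instead, we write the quadratic form that controls $R$ as a sum of squares, with one group of squares for each transversal. Bounding the squares in one way gives log-concavity. Bounding them in another way gives a Poincaré inequality.

The recursion in Lemma 2 adapts the "balanced demands" of [OAI], where a related conservation law appears. The estimates there use sets containing two elements of one class, so they require an ambient matroid. Our identity is exact and uses only subtransversals. Its use in §4 is in the spirit of the Bochner method of [CL]. The weights $q^{\text{nullity}}$ come from [BH, ALOV2], and the vertex gadget in §5.1 is a weighted form of one due to Ge and Štefankovič [GS].

### 1.5 Standard facts

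We use the following results from [BH, §2].

- **(L1)** A homogeneous polynomial of degree $n\ge2$ with nonnegative coefficients is Lorentzian if and only if its support is M-convex and every partial derivative of order $n-2$ is a quadratic form with at most one positive eigenvalue. Nonnegative linear forms are Lorentzian.
- **(L2)** Limits, products and nonnegative linear substitutions preserve the Lorentzian property.
- **(L3)** If $\sum_k a_kz^kx^{n-k}$ is Lorentzian, then $a_k/\binom nk$ is log-concave.

For a chain $P$ that is reversible with respect to $\mu$, the *Dirichlet form* of a function $g$ is

$$\tfrac12\sum_{X,Y}\mu(X)P(X,Y)(g(X)-g(Y))^2 .$$

The relaxation time is the least constant such that $\operatorname{Var}_\mu g$ is at most that constant times the Dirichlet form, for all $g$. If $P$ is positive semidefinite, the total variation distance from $\mu$ is at most $\varepsilon$ after $\lceil t_{\rm rel}\ln(1/(\varepsilon\mu_{\min}))\rceil$ steps [LP, Chapters 12–13].

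## 2. The identity

Fix a locally matroidal family and $0<q\le1$. The *nullity* $\nu(I)$ of a subtransversal is $|I|$ minus the largest size of an independent subset of $I$. Put

$$w(I)=\lambda(I)\,q^{\nu(I)}>0,\qquad Z_A=\sum_{I:\,h(I)=A}w(I).$$

The sum runs over all subtransversals with hole set $A$, independent or not. We write $Z_s$ and $Z_{st}$ for $Z_{\{s\}}$ and $Z_{\{s,t\}}$. Sums over $s\ne t$ run over ordered pairs.

For a transversal $T$ and $A\subseteq[n]$, let $T-A$ be $T$ with its elements in the classes indexed by $A$ removed. For $y\in\mathbb R^n$ define

$$D_T(y)=\Big(\sum_s y_s\Big)^2-\sum_{s\ne t}\frac{w(T)\,w(T-s-t)}{w(T-s)\,w(T-t)}\,y_sy_t .$$

**Lemma 1.** *For every $T$ and $y$,*

$$\text{(a)}\quad D_T(y)\ge\frac1n\Big(\sum_sy_s\Big)^2,\qquad\qquad
\text{(b)}\quad D_T(y)\ge\sum_s q^{\nu(T)-\nu(T-s)}\,y_s^2 .$$

*Proof.* The function $\rho(A)=\nu(T)-\nu(T-A)$ is the rank function of the dual of the matroid on $T$. The fraction in the definition of $D_T$ equals $q^{\rho(s)+\rho(t)-\rho(\{s,t\})}$. This is $q$ if $s$ and $t$ are parallel non-loops of the dual, and it is 1 otherwise.

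Partition $[n]$ into the parallel classes of non-loops of the dual and a singleton for each loop. With $\Pi$ denoting this partition,

$$D_T(y)=q\sum_sy_s^2+(1-q)\sum_{J\in\Pi}\Big(\sum_{s\in J}y_s\Big)^2 .$$

Each of the two sums of squares is at least $\frac1n(\sum_sy_s)^2$ by Cauchy–Schwarz. This gives (a).

A loop $s$ has $\rho(s)=0$ and contributes exactly $y_s^2$. Every other $s$ has $\rho(s)=1$ and contributes $qy_s^2$ through the first term. This gives (b). ∎

**Lemma 2.** *Let $\varphi$ be a real function on transversals and let $x\in\mathbb R^n$. Suppose that*

$$\sum_Tw(T)\varphi(T)=\sum_sZ_sx_s .$$

*Then there are vectors $y(T)\in\mathbb R^n$ with the following properties.*

1. *For every transversal $T$, $\ \sum_sy_s(T)=\varphi(T)$.*
2. *If $h(I)=\{s\}$, then $\sum_{a\in C_s}w(I+a)\,y_s(I+a)=w(I)\,x_s$.*
3. *We have*

$$\sum_Tw(T)\,D_T(y(T))=\sum_Tw(T)\varphi(T)^2-\sum_{s\ne t}Z_{st}\,x_sx_t. \tag{1}$$

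*Proof.* A *prefix* of length $k$ is a tuple $p=(p_1,\dots,p_k)\in C_1\times\dots\times C_k$. Let $\Phi(p)$ be the sum of $w(T)\varphi(T)$ over transversals extending $p$. Let $Z_s(p)$ be the total weight of the subtransversals whose only hole is $s$ and which contain $p_i$ for all $i\le k$ with $i\ne s$.

By induction on $k$, we construct numbers $u_k(p_1,\dots,p_k)$ such that every prefix of length $k$ satisfies

$$\Phi(p)=\sum_{s\le k}Z_s(p)\,u_s(p_1,\dots,p_s)+\sum_{s>k}Z_s(p)\,x_s. \tag{2}$$

For $k=0$ this is the hypothesis.

Let $p$ have length $k-1$ and let $a\in C_k$. Since $Z_k(pa)=Z_k(p)>0$, equation (2) for $pa$ defines $u_k(pa)$. Now sum these equations over $a\in C_k$. We have $\sum_a\Phi(pa)=\Phi(p)$, and $\sum_aZ_s(pa)=Z_s(p)$ for $s\ne k$. Comparing the sum with (2) for $p$ gives

$$\sum_{a\in C_k}u_k(pa)=x_k. \tag{3}$$

Regard $u_s$ as a function of a transversal that depends only on its first $s$ coordinates. Put

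$$y_s(T)=\frac{w(T-s)}{w(T)}\,u_s(T).$$

Property 1 is (2) for $k=n$. Property 2 follows from (3).

By property 1 and the definition of $D_T$,

$$w(T)D_T(y(T))=w(T)\varphi(T)^2-\sum_{s\ne t}w(T-s-t)\,u_s(T)\,u_t(T).$$

Fix $s<t$ and sum $w(T-s-t)u_s(T)u_t(T)$ over all $T$. Sum over coordinate $t$ first. Neither $w(T-s-t)$ nor $u_s$ depends on it, so (3) replaces $u_t$ by $x_t$. Summing over coordinate $s$ then replaces $u_s$ by $x_s$. The sum over the remaining coordinates gives $Z_{st}x_sx_t$. This proves (1). ∎

## 3. Proof of Theorem A

The case $n=1$ is trivial, so let $n\ge2$. Given $x\in\mathbb R^n$, apply Lemma 2 with the constant function $\varphi=\sum_sZ_sx_s/Z_\emptyset$. By Lemma 1(a), the left side of (1) is at least $Z_\emptyset\varphi^2/n$. Therefore

$$\sum_{s\ne t}Z_{st}x_sx_t\le\frac{n-1}{n}\cdot\frac{(\sum_sZ_sx_s)^2}{Z_\emptyset}.$$

Now let $A\subseteq[n]$ with $r=n-|A|\ge2$. Deleting the classes indexed by $A$ leaves a locally matroidal family, because a restriction of a matroid is a matroid. For that family the inequality reads

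$$Q_A\le\frac{r-1}{r}\cdot\frac{L_A^2}{Z_A}, \tag{4}$$

where

$$L_A=\sum_{s\notin A}Z_{A\cup\{s\}}x_s,\qquad Q_A=\sum_{s,t\notin A,\ s\ne t}Z_{A\cup\{s,t\}}x_sx_t .$$

Consider the polynomial

$$R_q=\sum_{A\subseteq[n]}Z_A\,z^{n-|A|}\prod_{s\in A}x_s .$$

It has the same support as $\prod_s(x_s+z)$, so its support is M-convex. Its nonzero derivatives of order $n-2$ are the polynomials $\partial_x^A\partial_z^{r-2}R_q$, and

$$
\begin{aligned}
\frac{2}{(r-2)!}\,\partial_x^A\partial_z^{r-2}R_q
&=r(r-1)Z_Az^2+2(r-1)L_Az+Q_A\\
&=r(r-1)Z_A\Big(z+\frac{L_A}{rZ_A}\Big)^2+\Big(Q_A-\frac{r-1}{r}\cdot\frac{L_A^2}{Z_A}\Big).
\end{aligned}
$$

By (4), this is one square plus a negative semidefinite form. It therefore has at most one positive eigenvalue, and $R_q$ is Lorentzian by (L1).

As $q\to0$ we have $R_q\to R$, so $R$ is Lorentzian by (L2). Setting all $x_s$ equal and applying (L2) and (L3) shows that $a_k/\binom nk$ is log-concave. This is the inequality with constant $\gamma_3$. ∎

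## 4. A Poincaré inequality and the proof of Theorem B

**Proposition 3.** *Let $\mathcal I$ be locally matroidal with $\mathcal B\ne\emptyset$. Let $g$ be a real function on the subtransversals of sizes $n$ and $n-1$, and let $\bar g$ be its $\lambda$-weighted mean on $\mathcal B$. Then*

$$\sum_{B\in\mathcal B}\lambda(B)(g(B)-\bar g)^2\le\sum_{\substack{I\in\mathcal I\\|I|=n-1}}\ \sum_{T\supset I}\lambda(T)\,(g(T)-g(I))^2. \tag{5}$$

*The inner sum runs over all completions of $I$, including dependent ones.*

*Proof.* Let $\bar g_q$ be the $w$-weighted mean of $g$ over all transversals. Put $\varphi=g-\bar g_q$ and $V_q=\sum_Tw(T)\varphi(T)^2$. Apply Lemma 2 with $x=0$. By (1) and Lemma 1(b),

$$\sum_{T,s}w(T)\,q^{\nu(T)-\nu(T-s)}\,y_s(T)^2\le V_q .$$

Property 1 of Lemma 2, followed by property 2, gives

$$V_q=\sum_Tw(T)\varphi(T)g(T)=\sum_{T,s}w(T)y_s(T)\,g(T)=\sum_{T,s}w(T)y_s(T)\big(g(T)-g(T-s)\big).$$

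By Cauchy–Schwarz,

$$V_q^2\le V_q\sum_{T,s}\lambda(T)\,q^{\nu(T-s)}\big(g(T)-g(T-s)\big)^2 .$$

So $V_q$ is at most the last sum. As $q\to0$, $V_q$ tends to the left side of (5) and the sum tends to the right side. ∎

**Proof of Theorem B, part 1.** Call the sets from which the walk resamples *blocks*. There is one block for each $I$ of size $n-1$ whose completions are all independent. There is also one block for each dependent transversal $U$ with $N(U)\ne\emptyset$. Each $B\in\mathcal B$ lies in exactly $n$ of these indexed blocks, one for each deleted element.

Thus the transition operator is $1/n$ times the sum, over blocks $\beta$, of the orthogonal projection in $L^2(\mu)$ onto the indicator of $\beta$. It is reversible and positive semidefinite. Its Dirichlet form is

$$\frac1n\sum_\beta\sum_{B\in\beta}\mu(B)(g(B)-g_\beta)^2,$$

where $g_\beta$ is the $\mu$-weighted mean of $g$ on $\beta$.

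Given $g$ on $\mathcal B$, extend it as follows. If the completions of $I$ form a block $\beta$ of the first kind, put $g(I)=g_\beta$. If an independent $I$ of size $n-1$ has the dependent completion $U$, put $g(I)=g(U)=g_{N(U)}$.

The right side of (5) becomes $\sum_\beta\sum_{B\in\beta}\lambda(B)(g(B)-g_\beta)^2$. Hence $t_{\rm rel}\le n$. If all transversals are independent, a nonconstant function of one coordinate attains equality.

**Part 2.** Take $\lambda\equiv1$, and let $g$ be the indicator of a set $S\subseteq\mathcal B$. For an infeasible transversal $U$ with $N(U)\neq\emptyset$, let $g(U)$ be the mean of $g$ on $N(U)$. For an independent $I$ of size $n-1$, let $g(I)$ be the average over its two completions. Then (5) gives

$$\frac{|S|\,|\mathcal B\setminus S|}{|\mathcal B|}\le\frac12\Big(e_1+\sum_U\frac{|N(U)\cap S|\,|N(U)\setminus S|}{|N(U)|}\Big),$$

where $e_1$ is the number of cube edges between $S$ and $\mathcal B\setminus S$.

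Let $e_2$ count the pairs in $S\times(\mathcal B\setminus S)$ that have a common infeasible neighbour in the cube. Each such pair has at most two such neighbours, and every nonzero term in the sum has $|N(U)|\ge2$. So the sum over $U$ is at most $e_2$.

A pair counted by $e_1$ is an edge of the polytope. A pair counted by $e_2$ lies in a square face of the cube that has at most three feasible vertices. The corresponding face of the polytope is a segment or a triangle, so this pair is also an edge.

The number of edges leaving $S$ is therefore at least $2|S||\mathcal B\setminus S|/|\mathcal B|$. This is at least $|S|$ when $|S|\le|\mathcal B|/2$.

**Part 3.** By part 1, the walk with $\lambda\equiv1$ gives an $\varepsilon$-uniform feasible set after $O(n^2+n\log(1/\varepsilon))$ steps. Each step uses $O(n)$ oracle calls.

Now apply the standard reduction from counting to sampling [JVV]. By sampling, find $a\in C_n$ that lies in at least a third of the feasible sets, and estimate that proportion. Then recurse on the delta-matroid with feasible sets $\{B\setminus\{a\}:a\in B\in\mathcal B\}$. One of the samples supplies its initial feasible set. ∎

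## 5. Proof of Theorem C

Let $\mathcal X$ be the set of transition systems of $G$ and let $\mathcal E\subseteq\mathcal X$ be the set of tours. Write $X\sim Y$ if $X$ and $Y$ differ by a switch. If the switch is at $v$, put $c(X,Y)=1/d_v$.

### 5.1 An inequality for switches

**Proposition 4.** *Let $g:\mathcal X\to\mathbb R$ have mean $\bar g$ on $\mathcal E$. Put $\Psi(X,Y)=(g(X)-g(Y))^2$ if at least one of $X,Y$ is a tour, and $\Psi(X,Y)=0$ otherwise. Then*

$$\sum_{M\in\mathcal E}(g(M)-\bar g)^2\le6\ln\Delta\sum_{\{X,Y\}:\,X\sim Y}c(X,Y)\,\Psi(X,Y).$$

*Proof.* **Step 1: an exact shuffle.** Place $k$ cards in positions $1,\dots,k$. Perform rounds $\ell=2,\dots,k$. In round $\ell$, for $i=\ell-1,\ell-2,\dots,1$ in turn, swap positions $i$ and $i+1$ with probability $i/(i+1)$. All these choices are independent.

After round $\ell$, the first $\ell$ cards are in uniformly random order. Indeed, card $\ell$ ends in a position at most $i$ with probability $\prod_{j=i}^{\ell-1}j/(j+1)=i/\ell$. Conditional on the choices in round $\ell$, the earlier cards are in uniformly random order by induction.

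Let $p_j$ be the probability of the $j$-th swap. Each index $i$ occurs at most $k-1$ times, so

$$\sum_jp_j(1-p_j)\le(k-1)\sum_{i=1}^{k-1}\frac1{i+1}\le(k-1)\ln k. \tag{6}$$

**Step 2: a 4-regular graph.** At each vertex $v$, fix a labelling $\sigma_v$ of its half-edges by $1,\dots,k$, where $k=2d_v$. Replace $v$ by $k$ parallel wires that start at these half-edges. For each swap of Step 1, in order, pinch the two wires involved into a vertex of degree four, called a *gate*. At the far end, join wire $2i-1$ to wire $2i$ for each $i$. This produces a connected 4-regular multigraph $F$. Let $n$ be its number of vertices.

The class $C_j$ of gate $j$ consists of two of its three pairings. The *crossed* pairing swaps the wires and has weight $p_j$. The *straight* pairing does not swap them and has weight $1-p_j$.

A transversal $T$ is a transition system of $F$. It induces a transition system $X_\sigma(T)$ of $G$, in which two half-edges at $v$ are paired if they are routed to joined wires. Every edge inside a gadget lies on one of these routes, so $T$ and $X_\sigma(T)$ have the same number of circuits.

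The weights $\lambda(T)$ form a probability distribution. By Step 1, if $T$ has this distribution then $X_\sigma(T)$ is uniform on $\mathcal X$. This holds for every choice of $\sigma$.

**Step 3: the independent sets.** The tours among the transversals form a delta-matroid (compare [Bo]). We verify what we need.

The binary cycle space of $F$ has dimension $n+1$. For a vector $\xi$ in it and a half-edge $f$, let $\xi(f)$ be the value of $\xi$ on the edge containing $f$. Each of the three pairings $\{f_1f_2\mid f_3f_4\}$ at a gate defines a linear functional

$$\xi\mapsto\xi(f_1)+\xi(f_2)=\xi(f_3)+\xi(f_4).$$

Call a subtransversal independent if its functionals are linearly independent. This family is locally matroidal.

For any transition system of $F$, the common kernel of its $n$ functionals consists of the unions of its circuits. So their nullity is the number of circuits minus one. In particular, the independent transversals are exactly the transversals that are tours.

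Let $I$ be independent with a single hole $j$. We claim that one of its two completions is a tour. Each of the three pairings at $j$ gives nullity at most one, and hence at most two circuits. Suppose the straight pairing gives two circuits. Its two passages at $j$ must lie on different circuits, since otherwise a switch would give three. The crossed pairing then merges the two circuits, which proves the claim.

Apply Proposition 3 to the function $T\mapsto g(X_\sigma(T))$. On a set with one hole, use the $\lambda$-weighted mean over its two completions. Write $T^j$ for $T$ with gate $j$ changed. By the claim, (5) becomes

$$\frac1{|\mathcal X|}\sum_{M\in\mathcal E}(g(M)-\bar g)^2\le\sum_jp_j(1-p_j)\sum_T\lambda(T)\,\Psi\big(X_\sigma(T),X_\sigma(T^j)\big). \tag{7}$$

**Step 4: averaging.** Average (7) over independent uniformly random labellings $\sigma_v$. Fix $T$ and a gate $j$ belonging to $v$. Changing $j$ exchanges the half-edges routed to two final positions. These positions do not depend on $\sigma$.

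If the two positions are joined, then $X_\sigma(T^j)=X_\sigma(T)$ and the term vanishes. This always happens when $d_v=1$.

Otherwise $(X_\sigma(T),X_\sigma(T^j))$ is uniform among the ordered pairs that differ by a switch at $v$, because relabelling acts transitively on these pairs. There are $|\mathcal X|\,d_v(d_v-1)$ of them.

Multiply the averaged inequality by $|\mathcal X|$ and use (6). For an unordered pair $\{X,Y\}$ differing by a switch at $v$, the coefficient of $\Psi(X,Y)$ is at most

$$\frac{2(2d_v-1)\ln(2d_v)}{d_v(d_v-1)}\le\frac{6\ln\Delta}{d_v},$$

since $d_v\ge2$. ∎

### 5.2 The split–merge chain

From now on, $U$ denotes a transition system with exactly two circuits. Let $N(U)$ be the set of tours $M\sim U$. It is nonempty because $G$ is connected. Put

$$W(U)=\sum_{M\in N(U)}c(U,M).$$

The *split–merge chain* chooses two passages as in Kotzig's chain. If they are distinct, it splits the tour there, obtaining some $U$. It then moves to $M'\in N(U)$ with probability $c(U,M')/W(U)$.

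Given $g:\mathcal E\to\mathbb R$, define $g(U)$ to be the mean of $g$ on $N(U)$ with weights $c(U,\cdot)$. Define

$$\mathcal K=\sum_{\{M,M'\}\subseteq\mathcal E:\ M\sim M'}c(M,M')(g(M)-g(M'))^2$$

and

$$
\begin{aligned}
\mathcal S&=\sum_U\sum_{M\in N(U)}c(U,M)(g(M)-g(U))^2\\
&=\sum_U\frac1{2W(U)}\sum_{M,M'\in N(U)}c(U,M)\,c(U,M')\,(g(M)-g(M'))^2 .
\end{aligned}\tag{8}
$$

Both chains choose a given unordered pair of passages at $v$ with probability $2/(md_v)$. So both transition matrices are symmetric. The Dirichlet form of Kotzig's chain is $\mathcal K/(m|\mathcal E|)$, and that of the split–merge chain is $2\mathcal S/(m|\mathcal E|)$.

Both matrices are also positive semidefinite. Kotzig's chain is lazy, and the split–merge matrix is a nonnegative diagonal matrix plus one positive semidefinite rank-one matrix for each $U$.

A switch turns a tour into either a tour or a system with two circuits. Proposition 4 therefore says

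$$\sum_{M\in\mathcal E}(g(M)-\bar g)^2\le6\ln\Delta\,(\mathcal K+\mathcal S). \tag{9}$$

For each $U$, name its circuits $A$ and $B$ and orient them. A *contact* is a pair $e=(\alpha,\beta)$, where $\alpha$ is a passage of $A$ and $\beta$ is a passage of $B$ at the same vertex $v$. Put $c_e=1/d_v$.

The two switches at $e$ give tours $M_e^+$ and $M_e^-$. Both traverse $A$ forwards, and they traverse $B$ forwards and backwards respectively. As $e$ varies, these tours list $N(U)$ without repetition. Put $\delta_e=g(M_e^+)-g(M_e^-)$.

Each pair of tours related by a reversal equals $\{M_e^+,M_e^-\}$ for exactly one $(U,e)$. Hence

$$\mathcal K=\sum_U\sum_ec_e\delta_e^2. \tag{10}$$

Since $\delta_e^2\le2(g(M_e^+)-g(U))^2+2(g(M_e^-)-g(U))^2$, we get $\mathcal K\le2\mathcal S$. The right side of (9) is then at most $18\,\mathcal S\ln\Delta$. So the split–merge chain has $t_{\rm rel}\le9m\ln\Delta$.

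### 5.3 Comparison with reversals

**Lemma 5.** *Let $e\ne e'$ be contacts of $U$ and let $\eta\in\{+,-\}$. Put $M=M_e^\eta$ and $M'=M_{e'}^{-\eta}$. There is a tour $X=X(e,e',\eta)$ with $M\sim X\sim M'$ and*

$$c(M,X)=c_{e'},\qquad c(X,M')=c_e .$$

*These tours can be chosen so that each of the triples $(U,M,X)$ and $(U,M',X)$ determines $(e,e',\eta)$.*

*Proof.* By reversing the orientation of $B$, we may assume $\eta=+$. Let $e=(\alpha,\beta)$ and $e'=(\alpha',\beta')$.

Starting at $\alpha$, write $A=A_1A_2$, where $A_1$ runs from $\alpha$ to $\alpha'$ and is empty if $\alpha=\alpha'$. Write $B=B_1B_2$ in the same way. Then $A_2$ and $B_2$ are nonempty, and so is at least one of $A_1,B_1$. Using a bar for the reverse of a trail, consider the cyclic words

$$M=A_1A_2B_1B_2,\qquad X=A_1\bar B_1\bar A_2B_2,\qquad M'=B_1\bar A_1\bar A_2B_2 .$$

The first step reverses $A_2B_1$, a closed trail at the vertex of $e'$. The second reverses $A_1\bar B_1$, a closed trail at the vertex of $e$. Both segments are nonempty and proper. Read backwards, the last word is the cyclic word $A_2A_1\bar B_1\bar B_2$, so it is indeed $M_{e'}^-$.

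The pair $(U,M)$ determines $e$ and $\eta$. The move from $M$ to $X$ removes two passages of $M$. Those among them that belong to $U$ are exactly the members of $\{\alpha',\beta'\}\setminus\{\alpha,\beta\}$. This determines $e'$.

Similarly, $(U,M')$ determines $e'$ and $\eta$. The move from $M'$ to $X$ removes two passages of $M'$. Those among them that belong to $U$ are exactly the members of $\{\alpha,\beta\}\setminus\{\alpha',\beta'\}$. This determines $e$. ∎

**Lemma 6.** *For every tour $M$,*

$$\sum_{U\sim M}\frac{c(U,M)}{W(U)}\le\frac12|V|\ln\Delta .$$

*Proof.* Fix $v$ and let $d=d_v$. The $d$ passages at $v$ are cyclically ordered along $M$. Splitting at two of them that are $k$ steps apart gives circuits with $k$ and $d-k$ passages at $v$. The resulting $U$ has $k(d-k)$ contacts at $v$, so $W(U)\ge2k(d-k)/d$.

For each $k$ with $1\le k\le d-1$, there are $d$ ordered pairs of passages $k$ steps apart. The splits at $v$ therefore contribute at most

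$$\frac d2\sum_{k=1}^{d-1}\frac1{2k(d-k)}=\frac12\sum_{k=1}^{d-1}\frac1k\le\frac12\ln(2d).$$

Summing over $v$ proves the lemma. ∎

We now bound $\mathcal S$ in terms of $\mathcal K$. For $e\ne e'$, any signs $\eta,\eta'$, and $X=X(e,e',\eta)$, Cauchy–Schwarz gives

$$\big(g(M_e^\eta)-g(M_{e'}^{\eta'})\big)^2\le3\big(g(M_e^\eta)-g(X)\big)^2+3\big(g(X)-g(M_{e'}^{-\eta})\big)^2+3\delta_{e'}^2 .$$

For $e=e'$, the last term alone is an upper bound. Substitute these bounds into the second line of (8).

Since $\sum_{e,\eta}c_e=W(U)$, the terms $3\delta_{e'}^2$ contribute $3\mathcal K$ by (10).

The terms of the first kind contribute

$$3\sum_U\frac1{W(U)}\sum_{e\ne e',\ \eta}c_ec_{e'}\big(g(M_e^\eta)-g(X(e,e',\eta))\big)^2 .$$

By Lemma 5, each triple $(U,M,X)$ occurs here at most once. So this contribution is at most

$$3\sum_{M\in\mathcal E}\Big(\sum_{U\sim M}\frac{c(U,M)}{W(U)}\Big)\sum_{X\in\mathcal E:\ X\sim M}c(M,X)(g(M)-g(X))^2 .$$

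By Lemma 6, this is at most $3\,\mathcal K\,|V|\ln\Delta$. The same argument with the triples $(U,M',X)$ gives the same bound for the terms of the second kind. Hence

$$\mathcal K+\mathcal S\le(4+6|V|\ln\Delta)\,\mathcal K\le9\,\mathcal K\,|V|\ln\Delta,$$

where the last step uses $3\ln\Delta\ge3\ln4>4$.

By (9), Kotzig's chain has $t_{\rm rel}\le54\,m|V|\ln^2\Delta$. Finally,

$$|\mathcal E|\le\prod_v(2d_v-1)!!\le\Delta^m,$$

which gives the stated mixing times. This proves Theorem C. ∎

**Remarks.** For bounded degree, the relaxation bound for the split–merge chain has the right order. A cycle with a loop at every vertex has relaxation time of order $m$, because its tours are independent choices of a direction for each loop. We do not claim that the bound for Kotzig's chain is optimal. We also do not address the other inequalities predicted by [EFLS, Conjecture 1.5].
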